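\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\mean}{mean}
\newcommand{\cV}{\mathcal{V}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{subject}{2020 Mathematics Subject Classification}
\newtheorem*{keywords}{Keywords}

\title{The conformal volume and the conformal spectrum of a Riemann surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a compact Riemann surface of genus $g\geq 2$. Its first conformal eigenvalue $\Lambda_1(X)$ is the supremum of the first Laplace eigenvalue over the conformal metrics of area one. Li and Yau proved that $\Lambda_1(X)$ is at most twice the conformal volume $V_c(X)$. We determine to what extent this inequality can be reversed. We prove that $V_c(X)\leq C\sqrt{\log g}\,\Lambda_1(X)$ for an absolute constant $C$, and that the factor $\sqrt{\log g}$ is optimal. In particular no function of $\Lambda_1$ bounds the conformal volume.
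\end{abstract}

\begin{subject}
30F10; 53C18; 58J50
\end{subject}

\begin{keywords}
Riemann surface, conformal volume, conformal eigenvalue, Laakso space
\end{keywords}

\section{Introduction}

Let $X$ be a compact connected Riemann surface of genus $g$. For a smooth conformal metric $h$ on $X$ let $0=\lambda_0(h)<\lambda_1(h)\leq\cdots$ be the eigenvalues of the Laplacian. The numbers
\[
\Lambda_k(X)=\sup_h\lambda_k(h)\area(X,h)
\]
form the \emph{conformal spectrum} of $X$. They are finite \cite{YY,Kor} and they satisfy $\Lambda_k(X)\geq 8\pi k$ \cite{CE}. The classical way to bound them from above is to map $X$ to a sphere, and this leads to the following invariant of Li and Yau \cite{LY}.

\begin{definition}
The \emph{conformal volume} of $X$ is
\[
V_c(X)=\inf_{\varphi}\ \sup_{\gamma}\ \area(\gamma\circ\varphi).
\]
Here $\varphi$ runs over the branched conformal immersions of $X$ in unit spheres $S^m$ of all dimensions, $\gamma$ runs over the conformal diffeomorphisms of $S^m$, and area is counted with multiplicity.
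\end{definition}

It is proved in \cite{LY} that
\begin{equation}\label{eq:LY}
\Lambda_1(X)\leq 2V_c(X)\leq 8\pi\left\lfloor\frac{g+3}{2}\right\rfloor ,
\end{equation}
the second inequality being the Brill--Noether bound for the gonality. The first one is an equality if $X$ has a conformal minimal immersion in a sphere by first eigenfunctions (see \cite{LY,EI,MR}). Kokarev \cite{Kok} bounded all the $\Lambda_k(X)$ by means of conformal volumes. Karpukhin and Stern \cite{KS} showed that $\Lambda_1(X)/2$ is itself a min-max value of the same kind as $V_c(X)$, in which the families $\gamma\circ\varphi$ are replaced by more general families of maps. This allowed them to replace $V_c(X)$ by $\Lambda_1(X)/2$ in several eigenvalue estimates.

These results leave open how far apart the two invariants can be. From \eqref{eq:LY} one gets $V_c(X)/\Lambda_1(X)\leq (g+3)/4$. As far as we know no sublinear bound was available, and it was not known whether this quotient is bounded independently of $g$. The following theorem gives its exact order of growth.

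\begin{theorem}\label{thm}
There are absolute constants $c,C>0$ such that the following holds for each $g\geq 2$.
\begin{enumerate}
\item Each compact Riemann surface $X$ of genus $g$ satisfies
\[
V_c(X)\leq C\sqrt{\log g}\ \Lambda_1(X).
\]
\item There exists a compact Riemann surface $X$ of genus $g$ such that
\[
V_c(X)\geq c\sqrt{\log g}\qquad\text{and}\qquad \Lambda_k(X)\leq Ck\ \text{ for all }k\geq 1.
\]
\end{enumerate}
\end{theorem}

By the first part, the method of Li and Yau finds the first conformal eigenvalue of each surface up to a factor $C\sqrt{\log g}$. By the second part, the conformal volume can be arbitrarily large while the whole conformal spectrum stays comparable to that of the sphere. The literature contains variants of $V_c$, defined with smooth immersions or with weakly conformal Lipschitz maps (see \cite{Kok}). The theorem holds for both. Indeed, for the first part we construct a smooth conformal embedding, and the proof of the second part applies to all Lipschitz maps which are conformal immersions almost everywhere.

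For the first part we replace $X$ by a weighted graph. Using Nash's theorem, it is enough to map that graph to a Euclidean space in such a way that each ball of radius $r$ receives energy at most $C\sqrt{\log g}\,\Lambda_1(X)r^2$. We build the map one scale at a time, each time adding coordinates which spread the energy already present. The new coordinates create new energy, and each vertex contributes to this at about $\log g$ scales. We choose them by a minimization, so that they are almost harmonic. An almost harmonic map spreads its own energy in at least one direction, and this turns the loss $\log g$ into $\sqrt{\log g}$. Metrics with controlled volume growth on graphs are used to bound eigenvalues in \cite{KLPT,Lee}; here we go from eigenvalues to growth, and the balls are Euclidean.

For the second part we take branched coverings of tori modelled on the spaces of Laakso \cite{La1}. A map from such a surface to a Euclidean space is close to a segment on some large piece, and a conformal map which magnifies that segment produces a large area. The use of the parallelogram law to find that piece is taken from the theory of bi-Lipschitz embeddings (see \cite{La2,LP}).

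\section{Notations and preliminaries}

The letters $c$ and $C$ denote positive absolute constants whose values may change from line to line. For a finite measure $\nu$ we write $\Var_\nu(f)=\min_{t}\int(f-t)^2d\nu$. In this section $X$ has genus $g\geq2$ and carries its hyperbolic metric $h_0$, of area $A=4\pi(g-1)$. We write $\Lambda=\Lambda_1(X)$, so $\Lambda\geq 8\pi$.

Fix a small absolute constant $\delta>0$ and a maximal $\delta$-separated subset $\cV$ of $X$. Divide $X$ into Voronoi cells $X_v$, $v\in\cV$, so that $B(v,\delta/2)\subset X_v\subset B(v,\delta)$. Put $a_v=\area(X_v)\leq1$. We join different points $u,v\in\cV$, and we write $u\sim v$, if their distance is at most $3\delta$. This graph is connected. Put $c_{uv}=\max(a_u,a_v)$. By the Bishop--Gromov inequality the balls $B(v,4\delta)$ have bounded overlap and $\area B(v,4\delta)\leq Ca_v$. Hence the degrees are bounded and
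\[
\sum_{u\sim v}c_{uv}\leq Ca_v .
\]
For a map $F$ from $\cV$ to a Euclidean space we put
\[
\Gamma F(v)=\sum_{u\sim v}c_{uv}|F(u)-F(v)|^2,\qquad \Delta F(v)=\sum_{u\sim v}c_{uv}(F(v)-F(u)),
\]
and $E(F)=\frac12\sum\Gamma F$. Sums without an index are taken over $\cV$.

The next lemma is the only place where the definition of $\Lambda$ is used.

\begin{lemma}\label{lem:test}
Let $\nu$ be a measure on $\cV$ of total mass $m>0$. There exists $f:\cV\to\mathbb{R}$ with $E(f)\leq C$ and
\[
\Var_\nu(f)\geq\frac{m}{2\Lambda}-C\max_v\frac{\nu_v}{a_v}.
\]
\end{lemma}

\begin{proof}
Let $\tilde\nu$ be the measure on $X$ having density $\nu_v/a_v$ on $X_v$. Approximate this density in $L^2$ by smooth positive functions $\sigma_i$. Let $U_i$ be a first eigenfunction of $\sigma_ih_0$ with $\int|dU_i|^2=1$. Its variance for the area measure of $\sigma_ih_0$ is at least $\Lambda^{-1}\int\sigma_i$. After subtracting constants the $U_i$ are bounded in $L^4(X)$. So for large $i$ the function $U=U_i$ has $\Var_{\tilde\nu}(U)\geq m/(2\Lambda)$.

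Let $f(v)$ be the mean of $U$ on $X_v$. Then
\[
\Var_{\tilde\nu}(U)=\Var_\nu(f)+\sum_v\frac{\nu_v}{a_v}\int_{X_v}(U-f(v))^2 .
\]
The balls $B(v,4\delta)$ satisfy the Poincar\'e inequality with an absolute constant, whatever the injectivity radius is \cite{Bu1}. This gives $\sum_v\int_{X_v}(U-f(v))^2\leq C$ and $E(f)\leq C$.
\end{proof}

Now we describe the discrete objects from which conformal embeddings are obtained.

\begin{definition}
Let $K,M\geq1$. A \emph{$K$-regular representation of density $M$} consists of a map $F$ from $\cV$ to a Euclidean space and a function $w:\cV\to(0,\infty)$ such that
\begin{enumerate}
\item $|F(u)-F(v)|^2\leq w(v)$ and $w(u)\leq Kw(v)$ whenever $u\sim v$;
\item for each point $p$ and each $r>0$ one has
\[
\sum_{v:\ |F(v)-p|\leq r}a_v\min(w(v),r^2)\leq Mr^2 .
\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:nash}
If such a representation exists, then $V_c(X)\leq C_KM$ with $C_K$ depending only on $K$.
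\end{lemma}

\begin{proof}
In this proof the constants may depend on $K$. For each $v$ there is a smooth map $\psi_v:B(v,2\delta)\to\mathbb{R}^3$ with $|\psi_v|,|d\psi_v|\leq C$ such that the inverse image of each ball of radius $s$ has area at most $Cs^2$. If $B(v,2\delta)$ is an embedded disc, use normal coordinates. Otherwise, since $\delta$ is small, it lies in a collar with metric $dt^2+\ell^2\cosh^2t\,d\theta^2$, $\theta\in\mathbb{R}/\mathbb{Z}$, and $\ell_v=\ell\cosh t(v)\leq1$ (see \cite[Chapter 4]{Bu2}). Then use $\psi_v=(t-t(v),\ell_ve^{2\pi i\theta})$.

Choose smooth functions $\eta_v:X\to[0,1]$, equal to $1$ on $B(v,\delta)$ and supported in $B(v,2\delta)$, with $|d\eta_v|\leq C$. Put $\phi_v=\eta_v/\sum_u\eta_u$ and
\[
\Phi=\Big(\sum_v\phi_vF(v),\ \big(\sqrt{w(v)}\,\eta_v\big)_{v\in\cV},\ \big(\sqrt{w(v)}\,\eta_v\psi_v\big)_{v\in\cV}\Big).
\]
On $X_v$ one has $|d\Phi|^2\leq Cw(v)$, and the first component of $\Phi$ is within $C\sqrt{w(v)}$ of $F(v)$. So for a large constant $C_1$ the conformal metric $h=C_1\big(\sum_v\phi_vw(v)\big)h_0$ is strictly larger than the form $d\Phi\cdot d\Phi$.

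We claim that each set $U=\{|\Phi-p|\leq r\}$ has $h$-area at most $CMr^2$. Consider the cells $X_v$ meeting $U$. For those with $w(v)\leq4r^2$ the points $F(v)$ lie in a ball of radius $Cr$, so these cells have total $h$-area at most $CMr^2$. If $w(v)>4r^2$, then the coordinate $\sqrt{w(v)}\,\eta_v$ does not vanish on $U$, because its oscillation on $U$ is at most $2r$. Hence $U\subset B(v,2\delta)$, and there are at most $C$ such $v$. For each of them the coordinates $\sqrt{w(v)}\,\eta_v\psi_v$ show that $U\cap X_v$ has hyperbolic area at most $Cr^2/w(v)$, hence $h$-area at most $Cr^2$. This proves the claim.

By Nash's theorem \cite{Na} the Riemannian metric $h-d\Phi\cdot d\Phi$ is induced by a smooth embedding $\Theta$ of $X$ in a Euclidean space. Then $\Psi=(\Phi,\Theta)$ is an embedding inducing $h$, and the claim also holds for $\Psi$. Let $\varphi$ be the composition of $\Psi$ with the inverse stereographic projection. For each $\gamma$ there are a point $p$ and $s>0$ such that $\gamma\circ\varphi$ induces the metric $4s^2(s^2+|\Psi-p|^2)^{-2}h$. By the claim its area is at most
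\[
CM\int_0^\infty\frac{4s^2}{(s^2+r^2)^2}\,2r\,dr=4CM. \qedhere
\]
\end{proof}

For a nonzero function $q:\cV\to[0,1]$ and for $S\subset\cV$ we put
\[
\|f\|_q^2=E(f)+\sum aqf^2,\qquad \capa(S)=\min\{\|f\|_q^2: f\geq1\text{ on }S\}.
\]
The minimizer takes values in $[0,1]$, and $\capa(\{v\})\leq Ca_v\leq C$. We put
\[
L=C_0\Lambda,
\]
where $C_0$ is a large absolute constant fixed in the next proof. We use the dyadic truncations of Maz'ya \cite{Ma}: for $f\geq0$ and $\tau\in2^{\mathbb{Z}}$ let $f_\tau=\min(\tau,(f-\tau)_+)$. Then $\sum_\tau f_\tau=f$ and $\sum_\tau E(f_\tau)\leq E(f)$.

\begin{lemma}\label{lem:cap}
Let $\nu$ be a measure on $\cV$ such that $\capa(S)\geq\frac12\min(\nu(S),L)$ for all $S\subset\cV$. Then $\sum\nu f^2\leq C\|f\|_q^2$ for all $f$.
\end{lemma}

\begin{proof}
The constants $C$ in this proof do not depend on $C_0$. For large $C_0$ we have $\capa(\{v\})<L/2$, so the hypothesis gives $\nu_v\leq Ca_v$. Consider the non-increasing function
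\[
\theta(m)=\tfrac18\big(1+\min(1,(L/m)^{1/3})\big).
\]
By induction on the number of elements of $S$ we prove $\capa(S)\geq m\theta(m)$, where $m=\nu(S)$. For $m\leq2L$ this follows from the hypothesis, so assume $m>2L$.

Apply Lemma \ref{lem:test} to the restriction of $\nu$ to $S$. For large $C_0$ the resulting variance is at least $m/(4\Lambda)$. Subtracting a median and taking the positive or the negative part, we find $f\geq0$ with
\[
E(f)\leq C,\qquad\sum_{S}\nu f^2\geq\frac{m}{8\Lambda},\qquad\nu(S\cap\{f>0\})\leq \frac m2.
\]
Let $n(\tau)=\nu(S\cap\{f>\tau\})$. Summing over $\tau\in2^{\mathbb{Z}}$ we have
\[
4\sum_\tau\tau^2n(2\tau)=\sum_\tau\tau^2n(\tau)\geq\frac14\sum_S\nu f^2,
\]
and therefore
\[
\sum_\tau\Big(\frac m\Lambda E(f_\tau)+\tau^2n(\tau)\Big)\leq C\sum_\tau\tau^2n(2\tau).
\]
So there exists $\tau$ such that $n_0=n(2\tau)>0$, $n(\tau)\leq Cn_0$, and $y=f_\tau/\tau$ satisfies $E(y)\leq Cn_0\Lambda/m$.

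Put $k=\lceil(m/\Lambda)^{1/3}\rceil$. Choose an interval $(t,t+1/k)\subset(0,1)$ such that the part of $S$ mapped into it by $y$ has mass at most $Cn_0/k$. Let
\[
S_+=S\cap\{y\geq t+1/k\},\qquad S_-=S\cap\{y\leq t\}.
\]
Then $n_0\leq\nu(S_+)\leq m/2\leq\nu(S_-)$, so both are proper subsets of $S$. Let $\zeta$ be the minimizer for $\capa(S)$ and put
\[
z=\max\big(-\zeta,\min(\zeta,\,2k(y-t)-1)\big).
\]
Then $z=\pm1$ on $S_\pm$, $|z|\leq\zeta$ and $E(z)\leq E(\zeta)+4k^2E(y)$. Using the positive and negative parts of $z$ we obtain
\[
\capa(S_+)+\capa(S_-)\leq\|z\|_q^2\leq\capa(S)+Cn_0(\Lambda/m)^{1/3}.
\]
On the other hand $\theta(m/2)-\theta(m)\geq\frac1{32}(L/m)^{1/3}$. By induction the left side is at least
\[
\nu(S_+)\theta(m/2)+\nu(S_-)\theta(m)\geq m\theta(m)-\frac{Cn_0}{k}+\frac{n_0}{32}\Big(\frac Lm\Big)^{1/3}.
\]
If $C_0$ is large, these inequalities give $\capa(S)\geq m\theta(m)$.

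In particular $\nu(S)\leq8\capa(S)$ for all $S$. For any $f\geq0$ it follows that
\[
\sum\nu f^2\leq16\sum_\tau\tau^2\nu(\{f\geq2\tau\})\leq128\sum_\tau\|f_\tau\|_q^2\leq128\|f\|_q^2 .
\]
For general $f$ apply this to $|f|$.
\end{proof}

The next lemma provides the coordinates that we add at each scale.

\begin{lemma}\label{lem:G}
For each nonzero $q:\cV\to[0,1]$ there exists a map $G$ from $\cV$ to the unit sphere of a Euclidean space such that
\begin{enumerate}
\item[(a)] $\|\langle G,p\rangle\|_q^2\leq L$ for each unit vector $p$;
\item[(b)] $\sum f^2\,\Gamma G\leq C\|f\|_q^2$ for each function $f$;
\item[(c)] $|\Delta G|\leq C(\Gamma G+aq)$ at each vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the space of functions on $\cV$ with the Euclidean norm $\|\cdot\|_q$, and let $g_v$ represent evaluation at $v$. We have $\|g_v\|_q^2=1/\capa(\{v\})>1/L$. Among the symmetric operators $Q$ with $0\leq Q\leq L$, minimize $\tr Q$ under the constraints $\langle Qg_v,g_v\rangle_q\geq1$ for $v\in\cV$. The operator $L\cdot\mathrm{Id}$ satisfies these constraints strictly. So a minimizer $Q$ has Lagrange multipliers $\nu_v\geq0$. This means that $\langle Qg_v,g_v\rangle_q=1$ whenever $\nu_v>0$, and that $Q$ minimizes $\tr((1-T)Q)$ on $\{0\leq Q\leq L\}$, where $T$ is the symmetric operator defined by $\langle Tf,f\rangle_q=\sum\nu f^2$.

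It follows that $Q=L$ on the eigenspaces of $T$ with eigenvalue larger than $1$, and $Q=0$ on those with eigenvalue less than $1$. So $Q$ and $T$ have a common orthonormal eigenbasis $f_i$, with eigenvalues $\kappa_i$ and $\mu_i$ respectively, and $\kappa_i>0$ implies $\mu_i\geq1$. In particular $\nu\neq0$. Let $G$ have the components $G^i=\sqrt{\kappa_i}f_i$ with $\kappa_i>0$. Then (a) holds, $|G(v)|^2=\langle Qg_v,g_v\rangle_q\geq1$, and
\begin{equation}\label{eq:EL}
\Delta G^i+aqG^i=\mu_i^{-1}\nu G^i .
\end{equation}
If $\nu_v>0$ then $|G(v)|=1$. If $\nu_v=0$ then \eqref{eq:EL} shows that $|G(v)|$ is at most a weighted mean of the values of $|G|$ at the neighbours of $v$. Since the graph is connected, the maximum principle gives $|G|=1$ everywhere.

Let $\Pi$ be the orthogonal projection onto the span of the $f_i$ with $\mu_i>1$. Since $\sum_{\mu_i>1}f_i(v)^2\leq1/L$, we have $|\Pi f(v)|\leq\|\Pi f\|_q/\sqrt L$. Also $\sum\nu(f-\Pi f)^2\leq\|f-\Pi f\|_q^2$. If $f\geq1$ on $S$, the triangle inequality in $L^2(S,\nu)$ gives
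\[
\sqrt{\nu(S)}\leq\sqrt{\nu(S)/L}\,\|\Pi f\|_q+\|f-\Pi f\|_q\leq\sqrt{1+\nu(S)/L}\,\|f\|_q .
\]
So $\nu$ satisfies the hypothesis of Lemma \ref{lem:cap}, and $\mu_i\leq C$ for all $i$. Since $|G|=1$ we have $\langle\Delta G,G\rangle=\frac12\Gamma G$. Multiplying \eqref{eq:EL} by $G^i$ and adding we find
\[
C^{-1}\nu\leq\tfrac12\Gamma G+aq\leq\nu .
\]
The right inequality and Lemma \ref{lem:cap} give (b). By \eqref{eq:EL} we have $|\Delta G|\leq\nu+aq$, so the left inequality gives (c).
\end{proof}

\begin{remark}
The constants in (b) and (c) do not depend on $\Lambda$. Property (b) says that the energy of $G$ is located where the measure $aq$ is, up to a term involving only the energy of the test function. This is what keeps the construction below under control.
\end{remark}

\section{Proof of the theorem}

We start with the first part. Because of Lemma \ref{lem:nash} and $\log A\leq C\log g$, it is a consequence of the following statement.

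\begin{lemma}\label{lem:rep}
There exists a $C$-regular representation of density $CL\sqrt{\log A}$.
\end{lemma}

\begin{proof}
Let $0<\rho\leq1/2$ be a small absolute constant, to be fixed below. Put $\varepsilon=\rho^2/\log A$ and $r_j=\rho^j$. Let $w_0$ be the indicator function of one vertex. For $j\geq1$, assuming $w_{j-1}$ is defined, put
\[
H_j=\{v:w_{j-1}(v)\geq r_{j-1}^2\}
\]
and
\[
q_j(v)=\begin{cases}1&\text{if }v\in H_j,\\ \varepsilon w_{j-1}(v)/r_j^2&\text{if }r_j^2/A\leq w_{j-1}(v)<r_{j-1}^2,\\ 0&\text{if }w_{j-1}(v)<r_j^2/A.\end{cases}
\]
Then $0\leq q_j\leq1$ and $q_j\neq0$. Let $G_j$ be the map of Lemma \ref{lem:G} for $q_j$, let $N_j$ be the set of vertices having a neighbour in $H_j$, and put
\[
w_j=w_{j-1}+r_j^2\big(a^{-1}\Gamma G_j+1_{N_j}\big).
\]
The functions $w_j$ and the sets $H_j$ increase with $j$, and $N_j\subset H_{j+1}$. Since $w_j-w_{j-1}\leq Cr_j^2$, the limit $w=\lim w_j$ exists, and $w-w_j\leq r_j^2$ if $\rho$ is small. We put $F=(r_jG_j)_{j\geq1}$. This map takes values in a Hilbert space, but its image spans a finite dimensional subspace.

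\emph{Regularity.} For $u\sim v$ we have $|F(u)-F(v)|^2\leq\Gamma F(v)/a_v\leq w(v)$. Assume $w(v)>0$ and let $j$ be the first index with $v\in H_j$. Then $w(v)\leq2r_{j-2}^2$, while each neighbour $u$ of $v$ has $w(u)\geq r_j^2$. So $w(u)\geq\rho^4w(v)/2$. By connectedness $w>0$ everywhere.

\emph{The effect of later steps.} Fix $v$. The indices $i$ with $v\in H_i$ contribute at most $2\rho^2w(v)$ to $\sum_ir_i^2q_i(v)$. If the second case in the definition of $q_i(v)$ occurs, then $v\in H_{i'}$ as soon as $i'-1-i\geq\log A$. So that case occurs at most $2+\log A\leq2\log A$ times, and each time it contributes at most $\varepsilon w(v)$. Hence
\begin{equation}\label{eq:budget}
\sum_{i\geq1}r_i^2q_i\leq4\rho^2w .
\end{equation}
Let $\xi$ be any function on $\cV$. If $v\in N_i$ has the neighbour $u\in H_i$, then $a_v\xi(v)^2\leq2c_{uv}\big((\xi(u)-\xi(v))^2+\xi(u)^2\big)$. Therefore $\sum_{N_i}a\xi^2\leq C\|\xi\|_{q_i}^2$. Together with (b) this gives $\sum a\xi^2(w_i-w_{i-1})\leq Cr_i^2\|\xi\|_{q_i}^2$. Adding over $i\geq j$ and using \eqref{eq:budget} we obtain
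\[
\sum a\xi^2(w-w_{j-1})\leq Cr_j^2E(\xi)+C\rho^2\sum a\xi^2w,
\]
with $C$ independent of $\rho$. We now fix $\rho$ so small that also $C\rho^2\leq1/2$. Then for all $j\geq1$ and all $\xi$
\begin{equation}\label{eq:future}
\sum a\xi^2w\leq2\sum a\xi^2w_{j-1}+Cr_j^2E(\xi).
\end{equation}
In particular $\sum aw\leq2$.

\emph{The density.} Fix $j\geq1$ and a vertex $v_*$. Write $r=r_j$ and $S=\{v:|F(v)-F(v_*)|\leq r\}$. It is enough to prove
\begin{equation}\label{eq:goal}
\sum_Sa\min(w,r^2)\leq CLr^2/\sqrt\varepsilon .
\end{equation}
Indeed, a ball of radius at most $r_1/2$ which meets $F(\cV)$ is contained in such a ball of comparable radius, and for larger balls we use $\sum aw\leq2$.

Let $f=|\langle G_j,G_j(v_*)\rangle|$. Then $f\leq1$, $f\geq1/2$ on $S$, and $\|f\|_{q_j}^2\leq L$ by (a). In particular $\sum_{H_j}af^2\leq L$, so $S\cap H_j$ contributes at most $4Lr^2$ to \eqref{eq:goal}. Let $\chi$ be equal to $0$ on $H_j$ and to $f$ elsewhere. Since $E(f-\chi)\leq C\sum_{H_j}af^2$, we have $E(\chi)\leq CL$. From the definition of $q_j$ and from $\sum a=A$ we get
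\begin{equation}\label{eq:mass}
\sum a\chi^2w_{j-1}\leq Lr^2/\varepsilon+r^2\leq m,\qquad\text{where } m=2Lr^2/\varepsilon .
\end{equation}
We have to gain a factor $\sqrt\varepsilon$ on this estimate. For this we use the earlier coordinates
\[
Y=\big(r_i(G_i-G_i(v_*))\big)_{i<j}.
\]
A vertex $v\notin H_j$ has $w_0(v)=0$ and belongs to no $N_i$ with $i<j$. So
\begin{equation}\label{eq:light}
a_vw_{j-1}(v)=\Gamma Y(v)\quad\text{and}\quad|Y(u)-Y(v)|\leq r/\rho\qquad\text{for }v\notin H_j,\ u\sim v.
\end{equation}

For $i<j$ put $T_i=\sum\chi^2(\Gamma G_i+aq_i)$. Outside $H_j$ we have $r_i^2\Gamma G_i\leq aw_{j-1}$ and $r_i^2q_i\leq\varepsilon w_{j-1}$. So \eqref{eq:mass} gives $T_i\leq2m/r_i^2$ and $\|\chi\|_{q_i}^2\leq CL$. By (b) the latter implies $T_i\leq CL$. Since the $r_i$ form a geometric sequence, (c) gives
\begin{equation}\label{eq:force}
\sum\chi^2|\Delta Y|\leq C\sum_{i<j}r_i\min(L,m/r_i^2)\leq C\sqrt{Lm}.
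\end{equation}

Let $P=Y/\sqrt{r^2+|Y|^2}$, so $|P|\leq1$. This is the gradient, at the point $Y$, of the convex function $\sqrt{r^2+|y|^2}$, whose Hessian is at least $r^2(r^2+|y|^2)^{-3/2}$. Hence for each edge $uv$ the number
\[
b_{uv}=\langle P(u)-P(v),Y(u)-Y(v)\rangle
\]
is non-negative, and $|Y(u)-Y(v)|^2\leq Crb_{uv}$ if $|Y|\leq2r+2r/\rho$ at both ends. Name the ends of each edge in such a way that $\chi(u)\geq\chi(v)$. Summation by parts gives
\begin{multline*}
\sum_{uv}c_{uv}\chi(u)^2b_{uv}=\sum\chi^2\langle P,\Delta Y\rangle\\
-\sum_{uv}c_{uv}\big(\chi(u)^2-\chi(v)^2\big)\langle P(v),Y(u)-Y(v)\rangle .
\end{multline*}
By the Cauchy--Schwarz inequality the last sum has absolute value at most $2\big(E(\chi)\sum\chi^2\Gamma Y\big)^{1/2}$. By \eqref{eq:mass}, \eqref{eq:light} and \eqref{eq:force} the right side is therefore at most $C\sqrt{Lm}$. With $Z=\{v:|Y(v)|\leq2r+r/\rho\}$, and using \eqref{eq:light} again, we conclude
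\begin{equation}\label{eq:cacc}
\sum_Z\chi^2\,\Gamma Y\leq Cr\sqrt{Lm}\leq CLr^2/\sqrt\varepsilon .
\end{equation}

Finally put $\vartheta=\min(1,(2-|Y|/r)_+)$ and $\xi=\chi\vartheta$. Then $\xi\geq1/2$ on $S\setminus H_j$ and $\sum a\xi^2w_{j-1}\leq\sum_Z\chi^2\Gamma Y$. For an edge $uv$ we have
\[
|\xi(u)-\xi(v)|\leq|\chi(u)-\chi(v)|+\chi(u)|\vartheta(u)-\vartheta(v)| .
\]
The last term is at most $\chi(u)|Y(u)-Y(v)|/r$, and by \eqref{eq:light} it vanishes unless $u\in Z$. So $E(\xi)\leq2E(\chi)+2r^{-2}\sum_Z\chi^2\Gamma Y$. Now \eqref{eq:future} and \eqref{eq:cacc} give $\sum_{S\setminus H_j}aw\leq CLr^2/\sqrt\varepsilon$. This proves \eqref{eq:goal}.
\end{proof}

We turn to the second part of the theorem. Let $n\geq1$ and $N=2^n$. Take $N$ copies of the flat torus $(\mathbb{R}/N\mathbb{Z})\times(\mathbb{R}/\mathbb{Z})$. We call them sheets and index them by $b\in\{0,1\}^n$. We write $b^i$ for the vector obtained from $b$ by changing its $i$-th coordinate. For an integer $0<t<N$ define $i(t)$ by the condition that $t$ is an odd multiple of $2^{i(t)-1}$. For each such $t$, cut all sheets along the slit $[t,t+\frac18]\times\{0\}$ and glue the sheets $b$ and $b^{i(t)}$ crosswise along it. This gives a connected branched covering of the torus. By the Hurwitz formula its genus is $1+N(N-1)/2$.

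To reach the other genera we use the additional slits
\[
[t+\tfrac k4,\,t+\tfrac k4+\tfrac18]\times\{0\},\qquad t=0,\dots,N-1,\quad k=1,2,3.
\]
Gluing one pair of sheets $\{b,b^1\}$ crosswise along one of them raises the genus by one. There are $3N^2/2$ such gluings available, which is more than the difference between the genera above for $n+1$ and $n$. So for each $g\geq2$ we obtain a Riemann surface $X$ of genus $g$, for some $n$ with $\log g\leq Cn$. We give $X$ the flat metric with cone points induced by the torus.

\begin{lemma}\label{lem:spec}
One has $\Lambda_k(X)\leq Ck$ for all $k\geq1$.
\end{lemma}

\begin{proof}
A ball of radius $r$ projects into an arc of length at most $2r$ in $\mathbb{R}/N\mathbb{Z}$. Let $l$ be minimal with $2^l>2r+1$. At most one slit meeting that arc changes a coordinate of index larger than $l$. So the ball meets at most $2^{l+1}$ sheets, each in an area at most $\min(\pi r^2,2r)$. Hence its area is at most $Cr^2$.

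Now let $0\leq l\leq n$. Consider the points lying over a dyadic interval of length $2^l$, in the $2^l$ sheets with given coordinates $b_{l+1},\dots,b_n$. This set has area $4^l$. Its diameter is at most $C2^l$, because while running once through the interval one can change each of the first $l$ coordinates by a detour of bounded length. These sets cover $X$, and so do the unit squares in the sheets. So each ball of radius $r\leq\operatorname{diam}X$ has area at least $cr^2$. It follows that each ball is covered by $C$ balls of half the radius.

For a compact metric space with this covering property, the following is proved in \cite[Corollary 3.2]{GNY}, developing \cite{Kor}. For each finite non-atomic measure $\mu$ there exist $k+1$ annuli $\{r\leq d(x,\cdot)<R\}$ of measure at least $c\mu(X)/k$ whose doubles $\{r/2\leq d(x,\cdot)<2R\}$ are disjoint. Apply this to the area measure of a conformal metric $h$. For each annulus take the piecewise linear function of $d(x,\cdot)$ which is $1$ on the annulus and $0$ outside its double. By the upper bound on areas, its Dirichlet integral is at most $C$. This integral is conformally invariant, so the min-max principle gives $\lambda_k(h)\area(X,h)\leq Ck$.
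\end{proof}

It remains to prove $V_c(X)\geq c\sqrt n$. Fix a branched conformal immersion $\varphi:X\to S^m\subset\mathbb{R}^{m+1}$ and put $W=\sup_\gamma\area(\gamma\circ\varphi)$. Let $\Phi$ be one of the maps $\gamma\circ\varphi$, so $\int|d\Phi|^2\leq2W$.

For an integer $0<t<N$ let $\Omega(t,b)$ be the union of the squares $(t,t+1)\times(0,1)$ in the sheets $b$ and $b^{i(t)}$. Let $\Omega(0,b)=\Omega(N,b)$ be the square $(0,1)^2$ in the sheet $b$. Let $f(t,b)$ be the mean of $\Phi$ on $\Omega(t,b)$ and let $\sigma(t,b)^2$ be the mean of $|\Phi-f(t,b)|^2$ on that set. By construction
\begin{equation}\label{eq:glue}
f(t,b)=f(t,b^{i(t)})\qquad(0<t<N).
\end{equation}
The Poincar\'e inequality for two unit squares glued along a segment of length at least $1/8$ gives
\begin{equation}\label{eq:poinc}
\sum_b\sum_{t=0}^{N-1}\big(\sigma(t,b)^2+|f(t+1,b)-f(t,b)|^2\big)\leq CW .
\end{equation}

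For $0\leq k\leq n$ let $\mathcal{D}_k$ be the set of dyadic intervals $I=[I^-,I^+]\subset[0,N]$ of length $2^k$. Put
\[
e_k=e_k(\Phi)=2^{-k}\sum_b\sum_{I\in\mathcal{D}_k}|f(I^+,b)-f(I^-,b)|^2,\qquad M_k=\sup_\gamma e_k(\gamma\circ\varphi).
\]
For $I\in\mathcal{D}_k$ with $k\geq1$ and midpoint $t$, let $d(I,b)=f(t,b)-\frac12(f(I^-,b)+f(I^+,b))$. The parallelogram law gives
\begin{equation}\label{eq:par}
e_{k-1}-e_k=2^{2-k}\sum_b\sum_{I\in\mathcal{D}_k}|d(I,b)|^2 .
\end{equation}
With \eqref{eq:poinc} this shows $M_n\leq\cdots\leq M_0\leq CW$.

A \emph{block of level} $k\geq1$ is a pair $B=(I,\beta)$, where $I\in\mathcal{D}_k$ and $\beta$ is the set of the $2^{k-1}$ vectors $b$ with given coordinates $b_k,\dots,b_n$. For $b\in\beta$ let $\alpha_b$ be the affine map on $I$ which agrees with $f(\cdot,b)$ at $I^-$ and $I^+$. Put
\begin{align*}
\alpha_B&=\mean_{b\in\beta}\alpha_b, & \ell_B&=|\alpha_B(I^+)-\alpha_B(I^-)|,\\
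D_B(b)&=\max_{t\in I\cap\mathbb{Z}}\big(|f(t,b)-\alpha_B(t)|+\sigma(t,b)\big), & D_B^2&=\mean_{b\in\beta}D_B(b)^2 .
\end{align*}
So $D_B$ measures how far $\Phi$ is on the block from a segment of length $\ell_B$. Finally put
\[
R_k=\sum_{l=1}^k2^{(l-k)/2}(e_{l-1}-e_l)+2^{-k}W .
\]

\begin{lemma}\label{lem:flat}
Summing over the blocks of level $k$, one has
\[
\sum_BD_B^2\leq CR_k\qquad\text{and}\qquad e_k-CR_k\leq\sum_B\ell_B^2\leq2e_k .
\]
\end{lemma}

\begin{proof}
Fix $B=(I,\beta)$. For a dyadic interval $J$ let $h_J$ be the tent function of height $1$ supported on $J$. At the integers of $I$ we have
\[
f(t,b)-\alpha_b(t)=\sum_{l=1}^k\ \sum_{J\in\mathcal{D}_l,\,J\subset I}d(J,b)h_J(t).
\]
The norm of this vector is at most $y(b)=\sum_{l=1}^k\max_{J\in\mathcal{D}_l,J\subset I}|d(J,b)|$.

For $1\leq i<k$ put $t_i=I^-+2^{i-1}$ and $t_i'=I^+-2^{i-1}$. At $t_i$ all tents of level $l<i$ vanish. For $l\geq i$ just one tent of level $l$ does not vanish there, and its value is $2^{i-l}$. Hence $\sum_i|f(t_i,b)-\alpha_b(t_i)|\leq2y(b)$, and the same holds for the $t_i'$. By \eqref{eq:glue} the maps $f(\cdot,b)$ and $f(\cdot,b^i)$ agree at $t_i$ and at $t_i'$. Since $t_i'-t_i\geq2^{k-1}$, the maximum of the norm of an affine map on $I$ is at most twice the sum of its norms at these two points. Therefore
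\[
\sum_{i<k}\mean_{b\in\beta}\ \max_I|\alpha_b-\alpha_{b^i}|^2\leq C\mean_{b\in\beta}y(b)^2 .
\]
We apply the Poincar\'e inequality of the discrete cube,
\[
\mean_{b\in\beta}|\alpha_b(t)-\alpha_B(t)|^2\leq\frac14\sum_{i<k}\mean_{b\in\beta}|\alpha_b(t)-\alpha_{b^i}(t)|^2,
\]
at $t=I^-$ and $t=I^+$. This gives
\[
D_B^2\leq C2^{-k}\sum_{b\in\beta}\Big(y(b)^2+\sum_{t\in I\cap\mathbb{Z}}\sigma(t,b)^2\Big).
\]
By the Cauchy--Schwarz inequality $y(b)^2\leq C\sum_l2^{(k-l)/2}\sum_{J\in\mathcal{D}_l,J\subset I}|d(J,b)|^2$. Summing over $B$ and using \eqref{eq:poinc} and \eqref{eq:par} we get the first statement.

For the second one, note that $2e_k=\sum_B\mean_{b\in\beta}|f(I^+,b)-f(I^-,b)|^2$. The term belonging to $B$ lies between $\ell_B^2$ and $2\ell_B^2+8D_B^2$.
\end{proof}

\begin{lemma}\label{lem:zoom}
Let $0\leq j\leq k$. Assume that for some $\Phi=\gamma\circ\varphi$ a block $B$ of level $k$ has $\ell_B>0$ and $D_B\leq2^{-j}\ell_B/20$. Then $M_{k-j}\geq2^{j-2}$.
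\end{lemma}

\begin{proof}
Write $B=(I,\beta)$, $r=2^{-j}\ell_B$, $t=I^-$ and $t'=I^-+2^{k-j}$. Then $|\alpha_B(t')-\alpha_B(t)|=r$. Let $\pi:\mathbb{R}^{m+1}\to S^{m+1}$ be the map $x\mapsto(x-\alpha_B(t))/r$ followed by the inverse stereographic projection. It is $2/r$-Lipschitz and it sends $\alpha_B(t)$ and $\alpha_B(t')$ to points at distance $\sqrt2$.

At least half of the $b\in\beta$ satisfy $D_B(b)\leq r/10$. For those $b$, the means of $\pi\circ\Phi$ on $\Omega(t,b)$ and on $\Omega(t',b)$ are at distance at least $\sqrt2-2/5>1$. Since $[t,t']\in\mathcal{D}_{k-j}$, it follows that $e_{k-j}(\pi\circ\Phi)\geq2^{j-k}2^{k-2}=2^{j-2}$.

Now $\pi$ maps $S^m$ conformally onto a round sphere of radius at most $1$. So $\pi\circ\Phi$ is a map $\gamma'\circ\varphi$ followed by a similarity of ratio at most $1$, and $e_{k-j}(\pi\circ\Phi)\leq e_{k-j}(\gamma'\circ\varphi)\leq M_{k-j}$.
\end{proof}

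We finish by proving $W\geq c\sqrt n$. Since $W\geq4\pi$ by \eqref{eq:LY}, we can assume that $n$ is large and that $W\leq\sqrt n$. Put $k_0=\lfloor n/2\rfloor$.

First we bound $M_{k_0}$ from below. Take a block $B=([0,N],\beta)$ of level $n$. Let $\mu$ be the mean of the normalized area measures of the sets $\Omega(t,b)$ with $0\leq t<N$ and $b\in\beta$. Since $\varphi_*\mu$ has no atoms, Hersch's lemma (see \cite{He,LY}) provides $\Phi=\gamma\circ\varphi$ with $\int\Phi\,d\mu=0$. By Lemma \ref{lem:flat}
\[
1\leq\int|\Phi-\alpha_B(0)|^2d\mu\leq2\ell_B^2+2D_B^2\leq C(e_n+R_n)\leq C(e_{k_0}+2^{-n/4}W).
\]
Since $n$ is large this gives $M_{k_0}\geq c$.

Next we claim that there is an absolute constant $K\geq2$ with the following property. If $k\leq k_0$, $s=\lceil K(M_k^2+\log n)\rceil$ and $k\geq2s$, then
\begin{equation}\label{eq:double}
M_{k-2s}>2M_k .
\end{equation}
Assume \eqref{eq:double} fails and choose $\Phi$ with $e_k\geq M_k/2$. Since $2^{-s/2}W\leq1$ and $M_k\geq c$, we have
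\[
\sum_{l=k-s+1}^kR_l\leq Ce_{k-2s}+C2^{-s/2}W\leq CM_k,
\]
with $C$ independent of $K$. So $R_l\leq CM_k/s$ for some $l$ with $k-s<l\leq k$. If $K$ is large, Lemma \ref{lem:flat} and $e_l\geq e_k$ show that the blocks of level $l$ satisfy $\sum_B\ell_B^2\geq M_k/4$ and $\sum_BD_B^2\leq CM_k/s$. Hence one of them has $\ell_B>0$ and $D_B\leq C\ell_B/\sqrt s$.

Let $j\geq0$ be minimal with $2^j>8M_k$. Then $2^j\leq16M_k+1\leq C\sqrt{s/K}$. So for large $K$ we have $j\leq s\leq l$ and $D_B\leq2^{-j}\ell_B/20$. Lemma \ref{lem:zoom} now gives $M_{k-2s}\geq M_{l-j}\geq2^{j-2}>2M_k$. This contradiction proves the claim.

Start at $k=k_0$ and replace $k$ by $k-2s$ as long as $k\geq2s$, recomputing $s$ each time. By \eqref{eq:double} the value of $M_k$ more than doubles at each step, and it stays between $c$ and $CW\leq C\sqrt n$. So there are at most $C\log n$ steps, and the squares of the values met add up to at most $CW^2$. Since $k<2s$ at the end, we obtain
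\[
k_0\leq C(W^2+\log^2n).
\]
For large $n$ this implies $W\geq c\sqrt n$. As $\varphi$ was arbitrary, $V_c(X)\geq c\sqrt n\geq c\sqrt{\log g}$. Together with Lemma \ref{lem:spec} this proves the second part of Theorem \ref{thm}.

\end{document}
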